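\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Pind}{\mathbb{P}^{\rm ind}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}

\begin{document}
\title{\bf The Onset of Charge in the Three-dimensional XY Model with a Chemical Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The pressure of the XY model on $\Z^3$ with chemical potential $\mu$ is determined near the onset of charge, for every coupling in the massive phase. It vanishes until $\mu$ reaches the mass $m$, and at $\mu=m+\delta$ it equals $\delta^2|\ln\delta|/(8\pi\kappa)$ to leading order as $\delta\downarrow0$. Here $1/\kappa$ is the kinetic mass, read off from the two-point function at $\mu=0$. The transition is therefore continuous, and the density rises as $\delta|\ln\delta|/(4\pi\kappa)$. This is the equation of state of a dilute two-dimensional Bose gas. In the dual picture it is the law predicted by Nelson for flux lines at the lower critical field. The proof uses no expansion in the coupling.
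\end{abstract}

\section{Introduction}

If a system with a conserved charge has an energy gap $m$, a chemical potential $\mu$ should have no effect on its ground state until $\mu$ reaches $m$. What happens immediately afterwards is an old question. The accepted answer, for bosonic excitations that do not bind, is that they form a dilute Bose gas. In two space dimensions Schick's formula \cite{Sch} then gives the energy per unit area at charge density $\rho$ as
\begin{equation}\label{schick}
e(\rho)\simeq m\rho+\frac{2\pi\kappa\rho^2}{|\ln\rho|},
\end{equation}
where $m+\kappa k^2/2$ is the energy of one excitation of small momentum $k$. In terms of $\delta=\mu-m$, the pressure and the density are
\begin{equation}\label{law}
p\simeq\frac{\delta^2|\ln\delta|}{8\pi\kappa},\qquad
\rho\simeq\frac{\delta|\ln\delta|}{4\pi\kappa}.
\end{equation}

The purpose of this paper is to prove \eqref{schick} and \eqref{law} for the XY model on $\Z^3$, that is, for the lattice $O(2)$ sigma model in $2+1$ dimensions.

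The law \eqref{law} has been predicted in several settings. Nelson \cite{Ne,NS} treated the flux lines of a type II superconductor as world lines of bosons. He concluded that thermal wandering replaces Abrikosov's magnetization curve \cite{Ab} near the lower critical field by a linear law with a logarithmic factor. Renormalization group arguments \cite{FH} give the same law at the density-driven Mott transition \cite{FWGF,RD} and for gapped antiferromagnets in a field \cite{SSS}. None of these derivations is rigorous.

The XY model connects the two pictures, since its Fourier transform is a gas of integer flux lines in which $\mu$ is the applied field. It is also a standard test case for simulations at finite density. Banerjee and Chandrasekharan \cite{BC} inferred from their data a second order transition at $\mu=m$, and expected mean field behavior with logarithmic corrections. Langfeld \cite{La} also found the onset at $m$, but his data suggested a faster than linear power, possibly a quadratic one, for the density.

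Rigorous work on the dilute gas goes back to Dyson \cite{Dy}. Lieb and Yngvason proved the leading term of the energy in three dimensions \cite{LY1} and in two \cite{LY2}. The next term in two dimensions was obtained in \cite{FGJMO}, and the dilute Bose--Hubbard gas is treated in \cite{MNW}. These results concern particles that move in an empty vacuum and interact by a given nonnegative pair potential. For the XY model we have found no proof in the literature of \eqref{law}, or even of its order of magnitude, at any coupling.

The obstacle is that here the vacuum is filled with charge fluctuations. They determine $m$ and $\kappa$, and they produce many-body forces that are not small and have no fixed sign. Indeed, world lines that do not touch {\it attract} each other (Lemma \ref{weights}(c)). Our main tool is a reweighting which turns all these forces into a Markov chain of lines with a nonnegative killing rate. Distant lines move almost independently in this chain, and two lines that have come close are almost certain to be killed. Nothing else about the interaction enters \eqref{law}.

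We shall prove \eqref{law} by matching bounds, assuming only that the susceptibility at $\mu=0$ is finite. Section 2 defines the model and gives the lower bound. Section 3 gives the upper bound and the final result, Theorem \ref{main}. The properties of the random walk expansion are derived in Appendix A, those of a single line in Appendix B, and the estimates on encounters of lines in Appendix C.

\section{Lower Bound for the Pressure}

We write $x=(x_\perp,x_3)$, call $x_3$ the height of $x$, and let $\Pi_t$ be the plane at height $t$. The partition function on the torus $(\Z/L\Z)^2\times\Z/T\Z$ is
\begin{align}
Z_{L,T}(\mu)&=\int\exp\Big(\beta\sum_x\sum_{\alpha=1}^3
\cos(\theta_x-\theta_{x+e_\alpha}-i\mu\delta_{\alpha3})\Big)\prod_x\frac{d\theta_x}{2\pi}\nonumber\\
&=\sum_{{\rm div}\,k=0}e^{\mu TN(k)}\prod_eI_{k_e}(\beta).\label{Z}
\end{align}
The last sum is over divergence free integer currents on the bonds, $N(k)$ is the flux through a horizontal plane, and $I_k$ is the modified Bessel function. The pressure is the even, convex function
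\begin{equation}\label{p}
p(\mu)=\lim_{L,T\to\infty}\frac1{L^2T}\ln\frac{Z_{L,T}(\mu)}{Z_{L,T}(0)}.
\end{equation}

Put $\phi_x=e^{i\theta_x}$, and let $G(x,y)=\langle\phi_x\bar\phi_y\rangle$ be the two-point function on $\Z^3$ at $\mu=0$ with free boundary conditions. Throughout we assume
\[
0<\beta<\beta_c:=\sup\Big\{\beta:\ \chi=\sum_yG(0,y)<\infty\Big\}.
\]
With $g(t)=\sum_{y\in\Pi_t}G(0,y)$, the parameters in \eqref{law} are
\begin{equation}\label{mk}
m=-\lim_{t\to\infty}\frac{\ln g(t)}t,\qquad
\kappa=\lim_{t\to\infty}\frac1{2t\,g(t)}\sum_{y\in\Pi_t}|y_\perp|^2G(0,y).
\end{equation}
The letters $c$ and $C$ denote positive constants that depend only on $\beta$.

We first express $p$ through the transfer operator. Let $Q_L=\{1,\dots,L\}^2$. On functions of $(\theta_x)_{x\in Q_L}$, let $\mathcal V$ be multiplication by the Boltzmann factor of the horizontal bonds of one layer. Let $\mathcal D$ multiply $e^{ik\cdot\theta}$ by $\prod_xI_{k_x}(\beta)$. Both are positive operators commuting with the charge $\mathcal N=\sum k_x$, and $Z_{L,T}={\rm Tr}\,(\mathcal V\mathcal De^{\mu\mathcal N})^T$. By the min-max principle, deleting one horizontal bond from all layers changes $T^{-1}\ln Z_{L,T}$ by at most $\beta$. Cutting $Q_L$ into smaller squares thus shows that the limit \eqref{p} exists and does not depend on the lateral boundary condition. From now on that condition is free.

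Let $\mathcal T$ be $\mathcal V^{1/2}\mathcal D\mathcal V^{1/2}$ divided by its norm. Its kernel is positive, so its top eigenvector $\Omega$ is unique and neutral. Its Fourier matrix elements within each charge sector are positive too. Hence the largest eigenvalue $e^{-E_N}$ in the sector $\mathcal N=N$ has an eigenvector with positive Fourier coefficients. We have $E_0=0$, $E_{-N}=E_N$ and
\begin{equation}\label{pL}
p(\mu)=\lim_{L\to\infty}p_L(\mu),\qquad p_L(\mu)=L^{-2}\max_N(\mu N-E_N).
\end{equation}
Let $\Phi_t$ be the sum of $\phi_x$ over $Q_L\times\{t\}$. In the cylinder $Q_L\times\Z$ consider
\[
Y_N(t)=\langle\Phi_0^N\bar\Phi_t^N\rangle=(\Phi^N\Omega,\mathcal T^t\Phi^N\Omega).
\]
The vector $\Phi^N\Omega\ne0$ has charge $N$ and nonnegative Fourier coefficients. Therefore $Y_N$ is log-convex, and
\begin{equation}\label{Y}
Y_N(t)\le e^{-(t-t')E_N}Y_N(t')\quad(t'\le t),\qquad
\lim_{t\to\infty}t^{-1}\ln Y_N(t)=-E_N.
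\end{equation}

To estimate $Y_N$ we use the random walk expansion of Symanzik and of Brydges, Fr\"ohlich and Spencer \cite{BFS}. Let $\nu_0$ be the uniform probability on the unit circle. For $j\ge1$ let
\[
d\nu_j(\phi)=\frac{(1-|\phi|^2)^{j-1}}{\pi(j-1)!}\,d^2\phi\qquad(|\phi|\le1).
\]
An {\it environment} is a finitely supported function $n:\Z^3\to\{0,1,2,\dots\}$. For a finite domain $\Lambda$, let $Z_n$, $\langle\cdot\rangle_n$ and $G_n$ refer to the measure $\exp(\beta\sum_{\langle xy\rangle}{\rm Re}\,\phi_x\bar\phi_y)\prod_xd\nu_{n_x}(\phi_x)$.

For a nearest neighbor walk $\gamma$, let $|\gamma|$ be its number of steps and $\gamma^+$ its endpoint. Let $\ell_\gamma(x)$ be its number of visits to $x$, not counting the final position. Define
\begin{equation}\label{w}
w_n(\gamma_1,\dots,\gamma_k)=(\beta/2)^{\sum|\gamma_i|}\,Z_{n+\ell}/Z_n,\qquad
\ell=\textstyle\sum_i\ell_{\gamma_i},
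\end{equation}
and define $\bar w_n$ in the same way with the final positions counted in $\ell$. Clearly
\begin{equation}\label{split}
w_n(\gamma,\gamma')=w_n(\gamma)\,w_{n+\ell_\gamma}(\gamma').
\end{equation}
The same rule applies to families of walks, and to a walk that is cut into two parts. Also, $w_n(\gamma)$ is $\beta/2$ times the weight $\bar w_n$ of $\gamma$ without its last step. Infinite domains are treated as increasing limits, and the domain is $\Z^3$ unless another is named.

\begin{lem}\label{weights}
In every domain and every environment the following hold.

{\rm(a)} The expectation of a monomial in the $\phi_x$, $\bar\phi_x$ is nonnegative, nonincreasing in $n$ and nondecreasing in the domain.

{\rm(b)} For every set $B$ of sites,
\[
\Big\langle\phi_{x_1}\cdots\phi_{x_k}\Big(\sum_{y\in B}\bar\phi_y\Big)^k\Big\rangle_n
=k!\sum_{\gamma_i:\,x_i\to B}\bar w_n(\gamma_1,\dots,\gamma_k).
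\]

{\rm(c)} Neither $w_n(\gamma)$ nor $\bar w_n(\gamma)$ decreases if $n$ is raised at sites off $\gamma$, or if such sites are removed from the domain.

{\rm(d)} $\bar w_n\le w_n$, and $\sum e^{c|\gamma|}w_n(\gamma)\le C$, the sum being over all walks from a given site. If $\ell\le2$ and $n=0$ on the support of $\ell$, then \eqref{w} is at least $c^{\sum|\gamma_i|}$.

{\rm(e)} If $n=n'$ within distance $R$ of $\gamma$, then $|\ln w_n(\gamma)-\ln w_{n'}(\gamma)|\le C|\gamma|e^{-cR}$.
\end{lem}

This is proved in Appendix A. Summing over the walks in (b) one at a time and using (a) gives the Gaussian inequality \cite{Br,BFS}
\begin{equation}\label{gauss}
Y_N(t)\le N!\,\big(L^2g(t)\big)^N.
\end{equation}

Next we describe one long walk. We write $\gamma:x\leadsto\Pi_j$ if $\gamma$ starts at $x$ and ends at its first visit to $\Pi_j$. For $j=x_3+1$ such a walk is called a {\it segment}. A {\it state} is a pair $(x,n)$ with $n$ supported at heights less than $x_3$.

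\begin{lem}\label{single}
The limits \eqref{mk} exist and lie in $(0,\infty)$, and $e^{mt}g(t)$ decreases to a positive limit. There is a function $h(x,n)\ge0$, nonincreasing in $n$, such that for all $n$ and all $j\ge x_3$
\begin{equation}\label{harm}
h(x,n)=\sum_{\gamma:\,x\leadsto\Pi_j}w_n(\gamma)\,h(\gamma^+,n+\ell_\gamma).
\end{equation}
On states it satisfies
\begin{equation}\label{hb}
ce^{mx_3}\le h(x,n)\le Ce^{mx_3}.
\end{equation}
\end{lem}

Together with \eqref{pL}, \eqref{Y} and \eqref{gauss} this already gives $E_N\ge m|N|$, so
\begin{equation}\label{zero}
p(\mu)=0\qquad\text{for }|\mu|\le m.
\end{equation}

By \eqref{harm} there is a Markov chain on states that moves from $(x,n)$ to $(\gamma^+,n+\ell_\gamma)$ by choosing the segment $\gamma$ with probability
\begin{equation}\label{q}
w_n(\gamma)\,h(\gamma^+,n+\ell_\gamma)/h(x,n).
\end{equation}
We call this chain a {\it line}, and let $X_j\in\Z^2$ be its transverse position after $j$ segments. By Lemma \ref{weights}(d) and \eqref{hb}, the length of a segment has an exponential tail, uniformly in the state.

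Let $\Q_t$ be the probability on walks from $0$ to $\Pi_t$ with weights $\bar w_0(\gamma)/g(t)$. Such a walk consists of $t$ segments and a remainder.

\begin{lem}\label{diff}
Uniformly in the initial state and in $z\in\Z^2$,
\begin{gather}
\E\max_{i\le j}|X_i-X_0|^4\le Cj^2,\label{mom}\\
\Pb\big(|X_j-z|\le\eps\sqrt j\big)\to0\quad\text{as }j\to\infty\text{ and }\eps\to0.\label{anti}
\end{gather}
Under $\Q_t$, the first $j$ segments have a density at most $C$ with respect to the line started from $(0,0)$. This density tends to $1$ uniformly as $t-j\to\infty$. The length of the remainder has an exponential tail, uniformly in $t$.
\end{lem}

Lemmas \ref{single} and \ref{diff} are proved in Appendix B.

Given a large time $s$ and several lines that start in one plane, we always put $\lambda=\ln s$. We let $\tau$ be the first time at which two of the lines are within distance $\lambda^{10}$ of each other. The law of independent lines is denoted by $\Pind$. Put
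\begin{equation}\label{F}
F_s(y)=\int_1^{1+s}e^{-|y|^2/4\kappa u}\,\frac{du}u=\ln_+\frac s{1+|y|^2}+O(1).
\end{equation}

\begin{lem}\label{hit}
Let two independent lines start from arbitrary states in one plane, with transverse separation $y$. For fixed $0<\eps\le1$, uniformly as $s\to\infty$,
\[
\frac{F_s(y)-C\lambda^{-4}}{\ln(1+s)}\le\Pind(\tau\le s)\le
(1+o(1))\,\frac{F_{(1+\eps)s}(y)+C\lambda^{-4}}\lambda.
\]
\end{lem}

The proof is in Appendix C. We use the lemma first to bound the area that one walk excludes for another,
\[
K_t=\sum_{y\in\Pi_0}\Q_t\otimes\Q_t\big(\gamma\cap(\gamma'+y)\ne\emptyset\big).
\]
Take $s=t-\lceil\ln t\rceil$. Call a walk {\it tame} if its segments and its remainder all have length at most $\lambda^2$. A given pair of walks intersects for at most $(|\gamma|+1)(|\gamma'|+1)$ values of $y$. By the exponential tails and the Schwarz inequality, the pairs that are not both tame contribute $o(1)$ to $K_t$.

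Suppose that two tame walks come within distance $\lambda^2$ of each other, in pieces that begin at heights $a$ and $b$. Then $|a-b|\le3\lambda^2$, and hence
\begin{equation}\label{tame}
|X_a-X'_a|\le3\lambda^2+3\lambda^4.
\end{equation}
During the last $t-s$ segments a tame walk moves by $O(\lambda^3)$. An intersection of tame walks therefore implies $\tau\le s$. By Lemma \ref{diff},
\[
K_t\le(1+o(1))\sum_y\Pind_y(\tau\le s)+o(1),
\]
where $y$ is the initial separation. The terms with $|y|>\lambda\sqrt s$ add up to $O(s/\lambda^2)$, by \eqref{mom}. To the others we apply Lemma \ref{hit} and the bound $\sum_yF_s(y)\le4\pi\kappa s+O(\sqrt s)$. Since $\eps$ is arbitrary,
\begin{equation}\label{K}
K_t\le(1+o(1))\,4\pi\kappa\,t/\ln t.
\end{equation}

We now bound $Y_N(t)$ from below by keeping only disjoint walks. Let $\pi_L$ be the measure that gives to each walk in the cylinder from $\Pi_0$ to $\Pi_t$ its weight $\bar w_0(\gamma)$ in $\Z^3$. Its total mass satisfies $|\pi_L|/L^2\to g(t)$ as $L\to\infty$. By Lemma \ref{weights}(b) and (c), for $z\ge0$,
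\[
\sum_{N\ge0}\frac{z^NY_N(t)}{(N!)^2}\ \ge\ \Xi(z):=\sum_{N\ge0}\frac{z^N}{N!}\,
\pi_L^{\otimes N}(\gamma_1,\dots,\gamma_N\text{ are disjoint}).
\]
We have $\Xi'(z)=\int\Xi_\gamma\,d\pi_L(\gamma)$, where $\Xi_\gamma$ is the part of $\Xi$ in which all walks avoid $\gamma$. Moreover $\Xi-\Xi_\gamma\le z\,\pi_L(\gamma'\text{ meets }\gamma)\,\Xi$. Integration in $z$ gives
\begin{equation}\label{Xi}
\ln\Xi(z)\ge z|\pi_L|-\tfrac12z^2L^2g(t)^2K_t.
\end{equation}
In the other direction, \eqref{Y}, \eqref{gauss} and $-E_N\le L^2p_L(\mu)-\mu N$ imply
\[
\ln\sum_{N\ge0}\frac{z^NY_N(t)}{(N!)^2}\le(t-t')L^2p_L(\mu)+zL^2g(t')e^{-\mu(t-t')}.
\]
Put $z=\zeta/g(t)$ and let $L\to\infty$. Since $p\ge0$,
\begin{equation}\label{var}
t\,p(\mu)\ge\zeta\Big(1-e^{-\mu(t-t')}\frac{g(t')}{g(t)}\Big)-\tfrac12\zeta^2K_t.
\end{equation}
For $\mu=m+\delta$ choose $t=\lfloor\eps/\delta\rfloor$ and $t'=\lfloor\sqrt t\rfloor$. By Lemma \ref{single} the parenthesis tends to $1-e^{-\eps}$ as $\delta\downarrow0$. Optimizing over $\zeta$ and inserting \eqref{K}, we find
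\[
p(m+\delta)\ge(1-o(1))\Big(\frac{1-e^{-\eps}}\eps\Big)^2\frac{\delta^2|\ln\delta|}{8\pi\kappa}.
\]
Letting $\eps\to0$ proves the first half of the result.

\begin{thm}[Lower bound]\label{lower}
For $0<\beta<\beta_c$, as $\delta\downarrow0$,
\[
p(m+\delta)\ge(1-o(1))\,\frac{\delta^2|\ln\delta|}{8\pi\kappa}.
\]
\end{thm}

\section{Upper Bound for the Pressure}

The argument has three steps.
\begin{itemize}
\item[1] The cylinder is cut into slabs of height $t\approx A/\delta$. The walks entering a slab are sorted into groups according to the square in which they start, and the interaction between groups is dropped. This costs a constant factor per walk, which is harmless for large $A$. The division into cells, with superadditivity to control the overfull ones, follows Lieb and Yngvason \cite{LY1,LY2}.
\item[2] The weight of a group is bounded by the survival probability of a Markov chain with killing.
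\item[3] The survival probability is estimated on intervals of length of order $t/\ln t$, by comparison with independent lines.
\end{itemize}

For $\bx=(x_1,\dots,x_k)$ in $\Pi_0$ and $t\ge1$, let $S_t(\bx)$ be the total weight $w_0$ of all families of walks from $\bx$ whose last steps go from $\Pi_{t-1}$ to $\Pi_t$. By Lemma \ref{weights}(b) it is $(\beta/2)^k/k!$ times a correlation function with $B=\Pi_{t-1}$. It can therefore only decrease if an environment is added or the domain is reduced. With \eqref{split} this gives
\begin{equation}\label{groups}
S_t(\bx,\bx')\le S_t(\bx)\,S_t(\bx').
\end{equation}
Let $S^L$ be the same quantity in the cylinder. Cutting the walks at their first visits to $\Pi_t$ gives likewise $S^L_{t+T}(\bx)\le S_t(\bx)\max_{\bx'}S^L_T(\bx')$. Since $Y_N(T-1)=N!(2/\beta)^N\sum_\bx S^L_T(\bx)$, we conclude from \eqref{Y} that
\begin{equation}\label{slab}
e^{-tE_N}\le\max\big\{S_t(\bx):\ \bx\in(Q_L\times\{0\})^N\big\}.
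\end{equation}

A {\it state of $k$ lines} consists of sites $x_1,\dots,x_k$ in one plane $\Pi_j$ and one environment $n$ supported below that plane. To walks $\gamma_i:x_i\leadsto\Pi_{j+s}$ we assign the weight
\begin{equation}\label{chain}
w_n(\gamma_1,\dots,\gamma_k)\prod_{i=1}^k\frac{h(\gamma_i^+,n+\ell)}{h(x_i,n)},
\qquad\ell=\textstyle\sum_i\ell_{\gamma_i}.
\end{equation}
The point is that each factor $h$ sees the past of {\it all} the lines.

\begin{lem}\label{dom}
The sum of \eqref{chain} over $\gamma_k$ is at most the weight \eqref{chain} of $\gamma_1,\dots,\gamma_{k-1}$ for the state $(x_1,\dots,x_{k-1};n)$.
\end{lem}

\begin{proof}
Let $\ell'=\ell-\ell_{\gamma_k}$. For $i<k$ use $h(\gamma_i^+,n+\ell)\le h(\gamma_i^+,n+\ell')$. By \eqref{split} and \eqref{harm}, the remaining sum over $\gamma_k$ is $h(x_k,n+\ell')/h(x_k,n)\le1$.
\end{proof}

The weights \eqref{chain} are symmetric in the lines and multiplicative under concatenation. By the lemma their sum is at most one. Hence they are the law $\Pb$ of a Markov chain with killing, on the event that it is alive at time $s$. The lemma also shows that the probability of being alive and in an event that concerns only some of the lines does not decrease when the other lines are discarded.

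Cut the walks counted by $S_t(\bx)$ at their first visits to $\Pi_t$. By Lemma \ref{weights}(d) and \eqref{hb},
\begin{equation}\label{surv}
S_t(\bx)\le C^ke^{-mtk}\,\Pb(\text{alive at }t),
\end{equation}
where the chain starts from $(\bx;0)$. The next two lemmas describe the chain before and after the time $\tau$.

\begin{lem}\label{far}
For large $s$ and every state of $k\le\lambda^2$ lines,
\[
\Pb(\text{\rm alive at }s,\ \tau>s)\le\Pind(\tau>s)+1/s,
\]
where the independent lines start from the states $(x_i,n)$.
\end{lem}

\begin{proof}
By Lemma \ref{dom}, the families with a segment longer than $\lambda^2$ have weight at most $Ckse^{-c\lambda^2}$. In the other families with $\tau>s$, distinct walks are more than $\lambda^2$ apart, by \eqref{tame}. For these, \eqref{split} and Lemma \ref{weights}(e) give
\[
w_n(\gamma_1,\dots,\gamma_k)\le\exp\big(Cks\lambda^2e^{-c\lambda^2}\big)\prod_iw_n(\gamma_i).
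\]
Finally, $h(\gamma_i^+,n+\ell)\le h(\gamma_i^+,n+\ell_{\gamma_i})$.
\end{proof}

\begin{lem}\label{near}
Let $\sigma(d,T)$ be the supremum of $\Pb(\text{\rm alive at }T)$ over all states of two lines at distance at most $d$. Then $\sigma(d,T)\to0$ as $T\to\infty$, uniformly for $d\ge1$ with $(\ln d)^2\le\frac12\ln T$.
\end{lem}

We also need to know that encounters of different pairs are almost exclusive. For $0<\eta<1$ let $\psi(u)=\int_\eta^1e^{-|u|^2/4\kappa v}\,dv/v$.

\begin{lem}\label{few}
Fix $q$ and $\eta$. For $q$ independent lines that start from arbitrary states at $x_1,\dots,x_q$ in one plane, uniformly as $s\to\infty$,
\[
\lambda\,\Pind(\tau\le s)\ge\sum_{i<j}\psi\big((x_i-x_j)/\sqrt s\big)-o(1).
\]
\end{lem}

Lemmas \ref{near} and \ref{few} are proved in Appendix C. They yield the survival probability on a short interval.

\begin{lem}\label{short}
For every $0<\eps<1$ there is a $B_0$ such that the following holds for every $K$ and all large $s$. If $k$ lines start in a square of area $\mathcal A$, with $\lambda\le k\le K\lambda$ and $B_0\le ks/\mathcal A\le K$, then for every environment below them
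\[
\Pb\big(\text{\rm alive at }s+\lceil\sqrt s\,\rceil\big)\le
\exp\Big(-(1-\eps)\frac{2\pi\kappa k^2s}{\mathcal A\lambda}\Big).
\]
\end{lem}

\begin{proof}
Let $u_1,\dots,u_q$ lie in a square of side $D$, and let $f_v$ be the planar Gaussian density with variance $\kappa v$ in each coordinate. Then
\[
\sum_{i,j}\frac{e^{-|u_i-u_j|^2/4\kappa v}}v=4\pi\kappa\int\Big(\sum_if_v(z-u_i)\Big)^2dz.
\]
Restrict the integral to the concentric square of side $D+2\sqrt D$ and use the Schwarz inequality. The result is at least $4\pi\kappa q^2D^{-2}(1-o(1))$ as $D\to\infty$, uniformly in $v\le1$. We may therefore fix $D$ and $\eta$, depending on $\eps$ but not on $q$, so that
\begin{equation}\label{posdef}
\sum_{i<j}\psi(u_i-u_j)\ge(1-\eps/4)\,2\pi\kappa q^2/D^2-\tfrac12q|\ln\eta|.
\end{equation}

Put $b=ks/\mathcal A$. Since $\mathcal A/s\to\infty$, the given square is covered by $J=(1+o(1))\mathcal A/(D^2s)$ cells of side $D\sqrt s$. The mean number of lines per cell is $\bar q=k/J=(1+o(1))bD^2$, which is bounded. Divide the lines of each cell into sets of $\lceil2\bar q\rceil$ lines and at most one smaller set. The size $q$ of a full set satisfies $q^2\ge2\bar qq$, and that of a smaller set satisfies $q^2\ge2\bar qq-\bar q^2$. Hence $\sum q^2\ge2\bar qk-J\bar q^2=k\bar q$.

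Under $\Pind$ the sets are independent. By Lemma \ref{few} and \eqref{posdef},
\[
-\lambda\ln\Pind(\tau>s)\ge k\big[(1-\eps/4)2\pi\kappa b-\tfrac12|\ln\eta|-o(1)\big]
\ge(1-\eps/2)\,2\pi\kappa kb,
\]
provided $B_0$ is large. By Lemma \ref{far}, the Markov property at $\tau$, and Lemma \ref{dom}, the probability to be estimated is at most
\[
\Pind(\tau>s)+1/s+\sigma\big(\lambda^{10},\lceil\sqrt s\,\rceil\big).
\]
The last two terms tend to zero, by Lemma \ref{near}. They can be absorbed in the exponential because $kb/\lambda$ stays between $B_0$ and $K^2$.
\end{proof}

To iterate this estimate we must keep most of the lines near their square for the whole time $t$.

\begin{lem}\label{long}
There is a constant $C_0$, depending only on $\beta$, with the following property. For $0<\eps<1$ and $U\ge1$ there is an $M$ such that, for all large $t$,
\[
S_t(\bx)\le\exp\big(-mtk+C_0k-(1-\eps)2\pi\kappa uk\big)
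\]
whenever $\bx$ consists of $k=uM^2\ln t$ points in a square of side $M\sqrt t$ and $1\le u\le U$. Without its last term the bound holds for every $\bx$.
\end{lem}

\begin{proof}
By \eqref{surv} it suffices to prove $\Pb(\text{alive at }t)\le2e^{-(1-\eps)2\pi\kappa uk}$. Let $\eps'>0$ be small. Call a line displaced at time $j$ if $|X_j-X_0|>\eps'M\sqrt t$.

Fix $1\le j\le t$ and a set $I$ of lines. Discard the other lines, use \eqref{hb}, and sum over the walks in $I$ one at a time with Lemma \ref{weights}(a) and (b). The probability that the chain is alive at time $j$ with all lines in $I$ displaced is then at most
\[
\Big(Ce^{mj}\sum_{y\in\Pi_{j-1},\ |y_\perp|>\eps'M\sqrt t}G(0,y)\Big)^{|I|}
\le\Big(\frac C{(\eps'M)^2}\Big)^{|I|},
\]
because $\kappa<\infty$. Thus the event that at least $\eps'k$ lines are displaced at some time $j\le t$ has probability at most $t\,2^k(C/(\eps'M)^2)^{\eps'k}$. Since $t\le e^k$, we can fix $M\ge2$ so that this is at most $e^{-2\pi\kappa Uk}$.

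Outside this event there are at all times at least $k'=\lceil(1-\eps')k\rceil$ lines in a square of area $\mathcal A=(1+2\eps')^2M^2t$. Take $B_0$ from Lemma \ref{short} for $\eps'$, and let $s=\lceil4B_0t/\ln t\rceil$. Then $\lambda=(1+o(1))\ln t$, and $k'$ and $\mathcal A$ satisfy the hypotheses of that lemma with a $K$ independent of $t$. The interval $[0,t]$ contains $(1-o(1))t/s$ consecutive intervals of length $s+\lceil\sqrt s\,\rceil$. At the start of each we select $k'$ lines in the square and apply Lemmas \ref{dom} and \ref{short}. By the Markov property, this part of the survival probability is at most
\[
\exp\Big(-(1-\eps'-o(1))\frac{2\pi\kappa k'^2t}{\mathcal A\ln t}\Big)\le e^{-(1-\eps)2\pi\kappa uk},
\]
if $\eps'$ was chosen small enough in terms of $\eps$.
\end{proof}

It remains to choose the parameters. Fix $A\ge8\pi\kappa$ and $0<\eps<1$, and put
\[
\mu=m+\delta,\quad t=\lfloor A/\delta\rfloor,\quad A'=A+C_0,\quad
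\kappa'=(1-\eps)\kappa,\quad u_*=\frac{A'}{2\pi\kappa'}.
\]
Take $M$ from Lemma \ref{long} with $U=u_*+1$, and cover $Q_L$ by squares of side $\lfloor M\sqrt t\rfloor$. Given $\bx$ as in \eqref{slab}, divide the points of each square into full groups of $\lceil u_*M^2\ln t\rceil$ points and at most one smaller group.

For a group of $k=uM^2\ln t$ points with $u\ge1$, Lemma \ref{long} gives
\[
\ln\big(e^{\mu tk}S_t\big)\le(A'u-2\pi\kappa'u^2)\,M^2\ln t\le\frac{A'^2}{8\pi\kappa'}\,M^2\ln t.
\]
The middle expression is nonpositive for a full group. For $u<1$ the left side is at most $A'M^2\ln t$, so the last bound still holds. Each square thus contributes that bound at most once. By \eqref{groups} and \eqref{slab}, for every $N\ge0$,
\[
t(\mu N-E_N)\le\Big\lceil\frac L{\lfloor M\sqrt t\rfloor}\Big\rceil^2\frac{A'^2}{8\pi\kappa'}\,M^2\ln t.
\]
Dividing by $tL^2$ and letting $L\to\infty$, we obtain
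\[
p(m+\delta)\le(1+o(1))\,\frac{(1+C_0/A)^2}{1-\eps}\,\frac{\delta^2|\ln\delta|}{8\pi\kappa}.
\]
Since $A$ may be large and $\eps$ small, we have proved the second half.

\begin{thm}[Upper bound]\label{upper}
For $0<\beta<\beta_c$, as $\delta\downarrow0$,
\[
p(m+\delta)\le(1+o(1))\,\frac{\delta^2|\ln\delta|}{8\pi\kappa}.
\]
\end{thm}

By convexity, the one-sided derivatives of $p$ at $m+\delta$ lie between the difference quotients formed with $m+(1\pm\eps)\delta$. This determines the density. It gives in particular $|\ln\rho|\sim|\ln\delta|$ and $p\sim\delta\rho/2$, which determine the Legendre transform. Together with \eqref{zero} and Theorem \ref{lower} we arrive at the main result.

\begin{thm}[Equation of state at the onset]\label{main}
Let $0<\beta<\beta_c$, and let $m,\kappa\in(0,\infty)$ be given by \eqref{mk}. Then $p(\mu)=0$ for $|\mu|\le m$, and
\[
\lim_{\delta\downarrow0}\frac{p(m+\delta)}{\delta^2|\ln\delta|}=\frac1{8\pi\kappa},\qquad
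\lim_{\delta\downarrow0}\frac{\rho(m+\delta)}{\delta|\ln\delta|}=\frac1{4\pi\kappa},
\]
where $\rho$ is either one-sided derivative of $p$. The energy density $e(\rho)=\sup_\mu(\mu\rho-p(\mu))$ satisfies
\[
e(\rho)=m\rho+(1+o(1))\,\frac{2\pi\kappa\rho^2}{|\ln\rho|}\qquad(\rho\downarrow0).
\]
\end{thm}

{\it Remarks:} 1. The second line of \eqref{Z} is a lattice superconductor of zero penetration depth in the sense of Peskin \cite{Pe}, with Bessel weights in place of Gaussian ones. There $\rho$ is the magnetic induction, $m$ the lower critical field and $1/\kappa$ the stiffness of a flux line. Theorem \ref{main} is Nelson's law for this model. Gaussian weights and a positive penetration depth are not treated here.

2. The theorem confirms the behavior expected in \cite{BC} and excludes a quadratic onset at any fixed $\beta<\beta_c$. It gives no rate of convergence and no uniformity as $\beta\uparrow\beta_c$, and it makes no assertion about long range order for $\mu>m$.

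\appendix
\section{Appendix: Properties of the Walk Weights}

We prove Lemma \ref{weights}. Parts (a)--(c) are familiar from \cite{BFS}, but we need them in this particular form. Let the domain be finite, and allow couplings $0\le J_{xy}\le\beta$, with the corresponding factors $J_{xy}/2$ in \eqref{w}. Removing a site amounts to switching off its couplings. The lower bound in (d) is needed only for $J=\beta$.

Write $\phi_x=r_xe^{i\theta_x}$. Ginibre's inequality \cite{Gi} states that, for any rotation invariant single site measures, $\langle f\rangle\ge0$ and $\langle ff'\rangle\ge\langle f\rangle\langle f'\rangle$. Here $f$ and $f'$ are any products of functions $\cos(k\cdot\theta)$ and of nonnegative, nondecreasing functions of single variables $r_x$. Thus monomials have nonnegative expectations, which are nondecreasing in $J$.

Conditioning on $r_u=r$ is the same as putting a unit spin at $u$ and multiplying its couplings by $r$. The conditional expectation of a monomial is therefore nondecreasing in $r$. Raising $n_u$ by one makes $r_u$ stochastically smaller. Indeed, it multiplies the density by a multiple of $1-r^2$ if $n_u\ge1$, while $r_u=1$ if $n_u=0$. This proves (a).

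Apart from the couplings, each weight is a product of factors $a_u(n)=Z_{n+\delta_u}/Z_n$, one for each visit counted. We have
\begin{equation}\label{a}
a_u(n)=\frac{\int W(|\phi|)\,d\nu_{n_u+1}}{\int W(|\phi|)\,d\nu_{n_u}},\qquad
W(r)=\exp\int_0^r\mathcal E(r')\,dr',
\end{equation}
where
\[
\mathcal E(r)=\sum_yJ_{uy}\,\langle e^{i\theta_u}\bar\phi_y\,|\,r_u=r\rangle_n\in[0,6\beta].
\]
Since $W$ is nondecreasing and $\nu_j$ has mass $1/j!$,
\begin{equation}\label{ab}
e^{-6\beta}\le(n_u+1)\,a_u(n)\le1.
\end{equation}
Lowering $J$, or raising $n_v$ for some $v\ne u$, lowers $\mathcal E$. It thus multiplies $W$ by a nonincreasing function of $r$. By the stochastic ordering just noted, $a_u$ does not decrease. This proves (c).

Integration by parts gives $\int\phi F\,d\nu_j=\int\bar\partial F\,d\nu_{j+1}$, where $\bar\partial=\partial/\partial\bar\phi$. Hence
\[
\langle\phi_xF\rangle_n=a_x(n)\Big\langle\bar\partial_xF+\sum_y\tfrac12J_{xy}\phi_yF\Big\rangle_{n+\delta_x}.
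\]
We iterate this identity. The remainder tends to zero, because the domain is finite and $w_n(\gamma)\le(\beta/2)^{|\gamma|}/\prod_x\ell_\gamma(x)!$ by \eqref{ab}. Expanding $\phi_{x_1},\dots,\phi_{x_k}$ in turn gives (b).

By removing the last step and using (a) and (b), we see that all walks from a site have total weight $w_n$ at most $\chi'=1+3\beta\chi$. Cutting a walk at $j$ places gives $\sum_\gamma\binom{|\gamma|}jw_n(\gamma)\le\chi'^{\,j+1}$. Therefore
\[
\sum_\gamma\Big(1+\frac1{2\chi'}\Big)^{|\gamma|}w_n(\gamma)\le2\chi'.
\]
The other claims in (d) follow from \eqref{ab}.

Let $G_n^D$ be the two-point function in a subdomain $D$. By (a), (b) and (c),
\begin{equation}\label{exit}
0\le G_n(x,y)-G_n^D(x,y)\le\sum_{\gamma:\,x\to y,\ \gamma\not\subset D}\bar w_n(\gamma).
\end{equation}
Take for $D$ the ball of radius $R$ about $u$, and apply \eqref{exit} and (d) to the system conditioned on $r_u=r$. It follows that changing $n$ outside $D$ changes $\mathcal E(r)$, and hence $\ln a_u$, by at most $Ce^{-cR}$. This proves (e).

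As the domain grows, the expectations of monomials and the factors $a_u$ converge monotonically. By (d) the sums over walks converge uniformly. All statements, including \eqref{exit}, therefore extend to infinite domains.\qed

\section{Appendix: Definition and Properties of a Single Line}

Long lines of the Ising model were described as a process with exponentially decaying memory by Campanino, Ioffe and Velenik \cite{CIV}. We give a direct construction of such a process for the present model.

\begin{proof}[Proof of Lemma \ref{single}]
The function $g=\lim_LY_1/L^2$ is positive, bounded and log-convex. So $g(t+1)/g(t)$ increases to a limit $e^{-m}\in(0,1]$, and $e^{mt}g(t)$ is nonincreasing.

For the lower bound we use the argument of the Simon--Lieb inequality \cite{Li}. Let $g^H$ be the analogue of $g$ in the half-space $H=\{x_3\ge0\}$. Cut a walk from $(0,0,t)$ to $\Pi_{-1-s}$ at its first visit to $\Pi_{-1}$. The first part lies in $H$ except for its last step. Lemma \ref{weights}(a)--(c) gives $g(t+1+s)\le(\beta/2)g^H(t)g(s)$. Letting $s\to\infty$, we get
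\begin{equation}\label{half}
ce^{-mt}\le g^H(t)\le g(t)\le Ce^{-mt}.
\end{equation}
Since $\chi<\infty$, this forces $m>0$.

Fix a Banach limit LIM, that is, a positive, shift invariant linear functional on bounded sequences that extends the ordinary limit. Define
\begin{equation}\label{h}
h(x,n)=\mathop{\rm LIM}_{T\to\infty}\ e^{mT}\sum_{y\in\Pi_T}G_n(x,y).
\end{equation}
This is nonincreasing in $n$. It is invariant under the horizontal lattice symmetries, and a unit upward translation multiplies it by $e^m$. For a state $(0,n)$ we have $G^H\le G_n\le G$, so \eqref{half} implies \eqref{hb}. Cutting walks at their first visit to $\Pi_j$ gives \eqref{harm} for each term of the sequence with $T\ge j$. The summands are at most $Ce^{mj}w_n(\gamma)$, so the sum converges uniformly in $T$ and commutes with LIM. The existence and positivity of $\kappa$ are shown in the next proof.
\end{proof}

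\begin{proof}[Proof of Lemma \ref{diff}]
We regard states up to translation. Two states $(0,n)$ and $(0,n')$ {\it agree to depth $k$} if $n=n'$ at all heights $\ge-k$. In that case use \eqref{exit} with $D=\{x_3\ge-k\}$, cutting the walks where they first leave $D$. For $T\ge0$ this gives
\begin{equation}\label{depth}
\sum_{y\in\Pi_T}|G_n(0,y)-G_{n'}(0,y)|\le\beta g(k)g(T+k+1)\le Ce^{-mT-2mk}.
\end{equation}
Hence $|h(0,n)-h(0,n')|\le Ce^{-2mk}$. Apply Lemma \ref{weights}(e) to segments of length at most $k/2$, and (d) to the others. It follows that the two laws \eqref{q} differ by at most $Ce^{-ck}$ in total variation. They also differ by at most $1-c$, because the single upward step has probability at least $c$ in every state.

Couple two lines optimally at each segment, as in \cite{BFG}. Each common segment increases the depth of agreement by one. A run of common segments is therefore infinite with probability at least $c$, and it ends at length $k$ with probability at most $Ce^{-ck}$. Consequently the time of the last disagreement has an exponential tail. If the initial states agree to depth $k$, then with probability $1-Ce^{-ck}$ there is no disagreement at all.

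Call a function $f$ of the state {\it regular} if its values on states that agree to depth $k$ differ by an amount exponentially small in $k$. Let $P$ be the transition operator. By the coupling, the oscillation of $P^jf$ is exponentially small in $j$. Since $\sup P^jf$ decreases and $\inf P^jf$ increases, $P^jf$ converges uniformly and exponentially fast to a constant $\bar f$. The coupling also shows that the $P^jf$ are regular uniformly in $j$. Hence $\sum_j(P^jf-\bar f)$ is regular.

The drift $f=\E(X_1-X_0)$ is regular, and $\bar f=0$ by symmetry. Put $\xi=\sum_{j\ge0}P^jf$, and let $\omega_j$ be the state at time $j$. Then
\[
M_j=X_j+\xi(\omega_j)
\]
is a martingale, $|M_j-X_j|\le C$, and its increments have uniformly bounded conditional exponential moments. Their conditional covariance matrix $\Gamma(\omega_j)$ is regular, and by symmetry $\bar\Gamma=\kappa_0\mathbf 1$ for some $\kappa_0$. Therefore, uniformly in the initial state,
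\begin{equation}\label{mart}
{\rm Cov}(M_j-M_0)=\kappa_0j\,\mathbf 1+O(1),\qquad
\E\max_{i\le j}|M_i-M_0|^4\le Cj^2,
\end{equation}
where the second bound is Burkholder's inequality. A segment that goes straight sideways for $\lceil2\sup|\xi|\rceil+1$ steps and then upward has probability at least $c$, by Lemma \ref{weights}(d). Thus ${\rm tr}\,\Gamma\ge c$, and $\kappa_0>0$.

The bound \eqref{mom} follows from \eqref{mart}. The exponential convergence of $P^j\Gamma$ implies $j^{-1}\sum_{i<j}\Gamma(\omega_i)\to\kappa_0\mathbf 1$ in $L^2$, uniformly in the initial state. By the martingale central limit theorem, $(X_j-X_0)/\sqrt j$ converges to a nondegenerate Gaussian along any sequence of initial states. This gives \eqref{anti}.

Finally, let $R(0,n)=\sum_{y\in\Pi_0}G_n(0,y)/h(0,n)$. This function is regular, by \eqref{depth}. Cutting walks at $\Pi_T$ shows that
\[
P^TR(0,n)=e^{mT}\sum_{y\in\Pi_T}G_n(0,y)/h(0,n).
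\]
For $n=0$ this decreases to $1$, so $\bar R=1$. Under $\Q_t$ the first $j$ segments have density $P^{t-j}R(\omega_j)/P^tR(0,0)$, which has the stated properties. The conditional law of the remainder is at most $C\bar w_n$, by \eqref{half}, so its length has an exponential tail.

Take $j=t-\lceil\sqrt t\,\rceil$. Under $\Q_t$ the mean of $|X_j|^2$ is $2\kappa_0t(1+o(1))$, and the further displacement has mean square $O(\sqrt t)$. The second limit in \eqref{mk} therefore exists and equals $\kappa_0$.
\end{proof}

\section{Appendix: Proof of the Lemmas on Encounters}

\begin{proof}[Proof of Lemma \ref{hit}]
If $|y|\le\lambda^{10}$, then $\tau=0$ and the claim follows from \eqref{F}. Assume $|y|>\lambda^{10}$. Let $b=\lceil\lambda^6\rceil$ and $U_j=M_{jb}-M'_{jb}$, where $M$ and $M'$ are the martingales of the two lines. By \eqref{mart}, an increment $V$ of $U$ has conditional mean zero, covariance $2\kappa b\mathbf 1+O(1)$ and fourth moment $O(b^2)$. Let $\varsigma$ be the first $j$ with $|U_j|\le a$, where $a$ is either $\frac12\lambda^{10}$ or $2\lambda^{10}$.

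The function $F$ satisfies
\[
\partial_uF_u-\kappa\Delta F_u=e^{-|y|^2/4\kappa},\qquad
|\nabla^i\partial_u^jF_u(y)|\le C(1+|y|)^{-i-2j}\quad(1\le i+j\le3).
\]
Let $|U|\ge a$ and $b\le u\le2s$. Use Taylor's formula on the event $|V|\le|U|/2$. On its complement use $0\le F_u\le C\lambda$ and the fourth moment. This gives
\begin{equation}\label{taylor}
|\E F_{u-b}(U+V)-F_u(U)|\le
C\Big(\frac1{|U|^2}+\frac{b^{3/2}}{|U|^3}+\frac{\lambda b^2}{|U|^4}\Big)\le\frac C{|U|^2}.
\end{equation}

To sum these errors, consider $f(y)=(1+|y|^2)^{-1/\lambda}\le1$. For $|y|\ge a$ it satisfies $\Delta f\ge c\lambda^{-2}|y|^{-2}f$, and $|\nabla^if|\le C|y|^{-i}f$ for $i\le3$. The same expansion gives, for large $s$,
\[
\E f(U+V)-f(U)\ge cb\lambda^{-2}|U|^{-2}f(U).
\]
Since $f(U)\ge c$ for $|U|\le s$, optional stopping yields
\[
\E\sum_{j<\min(\varsigma,\,2s)}|U_j|^{-2}\le C\lambda^2/b+2/s\le C\lambda^{-4}.
\]
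Let $s'\le2s$ be a multiple of $b$. Since $F_0=0$ and $|U_0-y|\le C$, optional stopping and \eqref{taylor} now give
\begin{equation}\label{stop}
\E\big[F_{s'-\varsigma b}(U_\varsigma);\ \varsigma b\le s'\big]=F_{s'}(y)+O(\lambda^{-4}).
\end{equation}

For the lower bound take $a=\frac12\lambda^{10}$ and $s'=b\lfloor s/b\rfloor$. The event in \eqref{stop} implies $\tau\le s$, the integrand is at most $\ln(1+s)$, and $F_s-F_{s'}\le b/s'$.

For the upper bound take $a=2\lambda^{10}$ and $s'=b\lfloor(1+\eps)s/b\rfloor$. Given $\tau\le s$, we have $\varsigma b\le s+b$ with probability $1-o(1)$, by \eqref{mom}. On that event the integrand is at least $(1-o(1))\lambda$, by \eqref{F}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{few}]
For large $s$ we have $F_s(y)\ge\psi(y/\sqrt s)$. If some pair starts within distance $\sqrt s/\lambda$, then $F_s\ge2\ln\lambda-C$ for this pair. Since $\psi$ is bounded, Lemma \ref{hit} then gives the claim.

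Otherwise let $\tau_a$ be the encounter time of the pair $a$. By inclusion and exclusion and Lemma \ref{hit}, it suffices to show for distinct pairs $a$ and $a'$ that
\[
\Pind(\tau_a\le\tau_{a'}\le s)\le o(1)\,\Pind(\tau_a\le s)+o(1/\lambda).
\]
By \eqref{mom}, $\Pind(\tau_a\le s/\lambda^4)=O(\lambda^{-4})$. Suppose that $s/\lambda^4<\tau_a\le s$. The pair $a'$ contains a line that is not in $a$. Condition on all the other lines. By \eqref{anti}, the separation of $a'$ at time $\tau_a$ exceeds $\sqrt s/\lambda^3$ with probability $1-o(1)$. When it does, the Markov property and Lemma \ref{hit} bound the probability that $a'$ meets within a further time $s$ by $C\ln\lambda/\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{near}]
We first show that
\begin{equation}\label{kill}
\sigma(d,2)<1\qquad\text{for every }d.
\end{equation}
Let the first line follow a shortest path in its plane to $x_2$ and then step upward, and let the second line step upward at once. By Lemma \ref{weights}(d) and \eqref{hb}, this has probability bounded below in terms of $d$. Both lines are now at one site $v$, in an environment $n$ with $n_v=0$.

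The next segment of the first line visits $v$. By the proof of Lemma \ref{dom}, the chain survives this step with probability at most $h(v,n+\delta_v)/h(v,n)$. Conditioning on $r_v$ as in Appendix A gives
\[
G_{n+\delta_v}(v,y)\le\langle r_v\rangle_{n+\delta_v}\,G_n(v,y).
\]
The density of $r_v$ on $[0,1]$ is proportional to $rW(r)$, with $1\le W\le e^{6\beta}$. Hence $\langle r_v\rangle_{n+\delta_v}\le1-c$. By \eqref{h} the ratio above is at most $1-c$, which proves \eqref{kill}.

Next let $d$ be large and $s=\lceil e^{(\ln d)^2}\rceil$, so that $\lambda^{10}\le\sqrt d$. For two lines at distance at most $d$, Lemmas \ref{hit} and \ref{far} give $\Pb(\text{alive at }s,\ \tau>s)\le C/\ln d$. Outside this event the chain has either died or reached distance at most $\sqrt d$ by time $s$. Thus
\[
1-\sigma(d,s+T)\ge(1-C/\ln d)\big(1-\sigma(\sqrt d,T)\big).
\]
We iterate until the distance is at most $R$. The terms $1/\ln d$ add up to at most $2/\ln R$, and the times $s$ add up to at most $2e^{(\ln d)^2}$. So for all large $R$ and all $d\ge1$,
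\begin{equation}\label{descent}
1-\sigma(d,T')\ge(1-C/\ln R)\big(1-\sigma(R,T)\big)\qquad\text{if }T'\ge T+2e^{(\ln d)^2}.
\end{equation}
Let $\sigma(d,\infty)$ be the decreasing limit of $\sigma(d,T)$. Taking $R$ fixed and $T=2$, we see from \eqref{kill} and \eqref{descent} that $\sigma_*:=\sup_d\sigma(d,\infty)<1$.

For fixed $d$ and $T$, the probability of being alive at time $T$ at distance greater than $D$ tends to zero as $D\to\infty$. This holds uniformly in the initial state, by Lemma \ref{dom} and \eqref{mom}. The Markov property therefore gives $\sigma(d,\infty)\le\sigma(d,T)\,\sigma_*$. Letting $T\to\infty$, we conclude that $\sigma(d,\infty)=0$ for every $d$.

Finally, if $(\ln d)^2\le\frac12\ln T$ and $T$ is large, \eqref{descent} implies
\[
\sigma(d,T)\le C/\ln R+\sigma\big(R,\lfloor T/2\rfloor\big).
\]
Let first $T$ and then $R$ tend to infinity.
\end{proof}

\end{document}
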